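\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theoremBG}{Theorem}
\renewcommand{\thetheoremBG}{\Alph{theoremBG}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\hatpi}{\widehat\pi}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}\newcommand{\cW}{\mathcal W}
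\newcommand{\fL}{\mathfrak L}\newcommand{\fS}{\mathfrak S}
\newcommand{\sfw}{\mathsf w}\newcommand{\sfL}{\mathsf L}\newcommand{\sfC}{\mathsf C}
\newcommand{\sfE}{\mathsf E}\newcommand{\sfB}{\mathsf B}\newcommand{\sfn}{\mathsf n}
\newcommand{\sfv}{\mathsf v}
\newcommand{\one}{\mathbf 1}
\newcommand{\SOS}{\textsc{sos}}
\DeclareMathOperator{\hull}{hull}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} (\emph{#2.})}

\title[The critical window of the Discrete Gaussian level lines]{The critical window and critical point\\ of the Discrete Gaussian level lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the low temperature $(2+1)$\textsc{d} Discrete Gaussian model above a hard floor, on an $L\times L$ box with zero boundary conditions. As $L$ grows, the surface gains one layer at a time. Chen and Lubetzky (2026) showed that each layer appears within a window of at most $L^{1/2+o(1)}$ side lengths, and asked for the true order of this window.

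We show that the window has width of order $1$, and find its profile. The probability of a macroscopic $h$ level line is $(1+e^{-\sfw_1(L-\sfL_h)})^{-1}+o(1)$, where $\sfw_1$ is the surface energy of the Wulff shape of unit area. We also locate the window: its center $\sfL_h$ exceeds the prediction of the Wulff variational problem by $(c+o(1))L^{1/3}$, for an explicit $c>0$ involving the first zero of the Airy function. Both results hold for the $|\nabla\phi|^p$ models with $p>1$. For the Solid-On-Solid model ($p=1$) we obtain the same profile, and a shift of exact order $L^{1/3}$.
\end{abstract}

\maketitle

\section{Introduction}

The $(2+1)$\textsc{d} Discrete Gaussian model and the Solid-On-Solid (\SOS) model describe the surface of a crystal by an integer height function. They are the cases $p=2$ and $p=1$ of the $|\nabla\phi|^p$ model. On a finite set $\Lambda\subset\Z^2$, with a floor at height zero, this is the distribution on $\phi:\Lambda\to\Z_+$ given by
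\[
\pi_\Lambda(\phi)\propto\exp\Big(-\beta\sum_{x\sim y}|\phi_x-\phi_y|^p\Big)\,,\qquad \phi\equiv0\text{ off }\Lambda\,.
\]
Write $\hatpi_\Lambda$ for the model without the floor. We take $\beta$ large, so that $\hatpi_\Lambda$ is rigid and has an infinite-volume limit $\hatpi_\infty$ \cite{BW82}. The floor pushes the surface up to make room for downward fluctuations. In an $L\times L$ box the result is a stack of nested plateaus, bounded by \emph{level lines}, and their number grows with $L$. Our subject is the transition at which this number goes from $h-1$ to $h$.

\subsection{Previous work on the level lines above a hard floor}

\subsubsection{The plateau and its boundary}
Entropic repulsion in these models was established by Bricmont, El Mellouki and Fr\"ohlich \cite{BEF86}. The height of the top plateau was found by Caputo et al.\ \cite{CLMST14,CLMST16} for \SOS, and by Lubetzky, Martinelli and Sly \cite{LMS16} for $p>1$. The top level lines follow the sides of the box and round off its corners along arcs of a Wulff shape \cite{CLMST16,CL26}. The same shape governs the Ising model in a field of order $1/L$ \cite{SS96}. Along the sides, Chen and Lubetzky \cite{CL25} obtained Ferrari--Spohn limits for $p>1$, and Chen, Hegde, Kim and Serio \cite{CHKS26} recently showed that the \SOS\ fluctuations have exact order $L^{1/3}$. A $(1+1)$\textsc{d} model of the corner is analyzed in \cite{DLZ26}.

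\subsubsection{The emergence of a new layer}
Let $\cW$ be the Wulff shape of the model (see \S\ref{sec:contours}) and $\tau_0$ the surface tension along an axis. Let $\sfw_1=2\sqrt{|\cW|}$, which is the surface energy of the Wulff shape of unit area, and put $q_h=\hatpi_\infty(\phi_o=h)$. The problem of the critical window was raised for \SOS\ in \cite[\S1.1]{CLMST16}. The best bound to date is the following.

\begin{theoremBG}[{\cite[Thms.~1.2 and~1.4]{CL26}}]\label{thm:CL}
Fix $p\geq1$ and $\beta$ large. There are $L_c=(1+o(1))(2\tau_0+\sfw_1/2)/q_h$ such that, as $h\to\infty$, the probability of a macroscopic $h$ level line in the $L\times L$ box is $o(1)$ if $L<L_c-L_c^{1/2+o(1)}$, and is $1-o(1)$ if $L>L_c+L_c^{1/2+o(1)}$.
\end{theoremBG}

That work also places $L_c$ within $L^{1/2+o(1)}$ of the threshold of a variational problem \cite[\S5]{CL26}. It leaves open the order of the window for every $p\geq1$, including whether the upper bound can be improved to $O(\sqrt L)$ and whether there is any lower bound \cite[\S1.5]{CL26}.

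\subsection{Main results}
Set $N=1/q_h$. Let $Z^j_\ell$ be the partition function of the $\ell\times\ell$ box above the floor, with boundary conditions $j$. Define the gain per site from the new layer, and the side length at which the variational problem predicts its onset, by
\begin{equation}\label{eq:Lstar}
\Delta=\frac1{\ell^2}\log\frac{Z^h_\ell}{Z_\ell^{h-1}}\quad\text{for }\ell=\lceil N^{0.9}\rceil\,,\qquad\quad L_*=\frac{2\tau_0+\sfw_1/2}{\Delta}\,.
\end{equation}
We will see that $\Delta=(1+o(1))q_h$. Let $p_h(L)$ be the probability that, in the $L\times L$ box, some $h$ level line encloses at least $L_*^2/2$ sites. Our first theorem determines the window.

\begin{theorem}[Critical window]\label{thm:window}
Fix $p\geq1$ and $\beta$ large enough. There are real numbers $\sfL_h=(1+o(1))L_*$ such that, for every sequence $\delta_h\to0$,
\[
\log\frac{p_h(L)}{1-p_h(L)}=(\sfw_1+o(1))(L-\sfL_h)\qquad\text{uniformly over }|L-L_*|\leq\delta_hL_*
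\]
as $h\to\infty$. In particular,
\[
\lim_{h\to\infty}\ \sup_{L\geq1}\bigg|p_h(L)-\frac1{1+e^{-\sfw_1(L-\sfL_h)}}\bigg|=0\,.
\]
\end{theorem}

Thus $p_h(L)\to0$ if and only if $L-\sfL_h\to-\infty$, and $p_h(L)\to1$ if and only if $L-\sfL_h\to\infty$. At any bounded distance from $\sfL_h$, both outcomes have probability bounded away from zero.

\begin{remark*}
Couple all the boxes monotonically. The first side length at which layer $h$ is present is then asymptotically distributed as $\lceil\sfL_h+\Xi/\sfw_1\rceil$, for a standard logistic variable $\Xi$. The area threshold in $p_h(L)$ is immaterial: by Lemma~\ref{lem:loops}, for $L=(1+o(1))L_*$ the probability of an $h$ level line of length at least $\log L$ is $p_h(L)+o(1)$.
\end{remark*}

The second theorem locates the window. Let $\sigma^2>0$ be the curvature of $\partial\cW$ at $(\tau_0,0)$, let $-\omega_1$ be the largest zero of the Airy function, and put $\lambda_1=\omega_1(\sigma^2/2)^{1/3}$.

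\begin{theorem}[Critical point]\label{thm:point}
Fix $p>1$ and $\beta$ large enough. As $h\to\infty$,
\[
\sfL_h=L_*+(2\lambda_1+o(1))\,N^{1/3}\,.
\]
For $p=1$ one has $(2\lambda_1-o(1))N^{1/3}\leq\sfL_h-L_*\leq O(N^{1/3})$.
\end{theorem}

Since $N\asymp L_*$, the variational prediction $L_*$ lies far below the window. The new layer has probability $\exp(-\Theta(L_*^{1/3}))$ there.

\subsection{Proof ideas}

\subsubsection*{Convexity in the side length}
Near $L_*$ the partition function is essentially $Z^++Z^-$, according to whether layer $h$ is present. In \cite{CL26} the window is bounded by the additive error in an estimate of $\log(Z^+/Z^-)$. Reducing this error to $O(1)$ would require a precise analysis of all $h$ level lines. We estimate increments instead.

On an $a\times b$ rectangle, the four functions theorem shows that $\log Z^+$ and $\log Z^-$ are each convex in $a$, up to a negligible error. Swapping two copies of the surface along a path where they agree (in the spirit of \cite{She05}) shows that $\log Z^-$ is nearly linear. Convexity then turns a rough estimate of $\log(Z^+/Z^-)$ into an estimate of its increment with error $o(1)$. The resulting profile is the one familiar from the rounding of first-order transitions by a field \cite{BK95}.

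\subsubsection*{Absorbing the area into a tilt}
We cut the top level line into independent pieces, as in Ornstein--Zernike theory \cite{DKS92,CIV03,IST15,CL25}. By Stokes' formula, its area reward is the integral along the line of a field with values in $\partial\cW$. This turns each quarter of the line into a random walk with a slowly varying drift, as in the work of Dobrushin and Hryniv \cite{DH96}. What remains is the area between the walk and the flat sides of the box. Its cost is given by the ground state of the Ferrari--Spohn diffusion \cite{FS05,ISV15}.

\subsubsection*{The wall}
To prevent the line from interacting with the boundary, \cite{CLMST16,CL26} move the boundary far away. That would erase the $L^{1/3}$ term. We move the boundary too, but put a high ceiling on a thin frame around the box. The ceiling repels the line like a hard wall, with a negligible effect on its local weights.

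\subsection{Organization}
Section~\ref{sec:prelim} collects notation and the results we quote. Section~\ref{sec:floor} estimates the effect of the floor, and Section~\ref{sec:walk} builds the random walk. Section~\ref{sec:odds} bounds the odds of the new layer, and Section~\ref{sec:window} proves both theorems.

\subsection{Open problems}
We do not identify the constant in Theorem~\ref{thm:point} for \SOS. There the lower level lines also fluctuate on scale $L^{1/3}$, and we expect them to contribute. The conjectured Brownian fluctuations near the corners \cite[\S1.5]{CL26} also remain open.

\section{Preliminaries}\label{sec:prelim}

Throughout, $p$ and $\beta$ are fixed, $h\to\infty$, and $m=\lceil\log^2N\rceil$. The absolute constant $c_0$ may change from line to line, $\epsilon>0$ is a small absolute constant, and $\beta$ is large in terms of $c_0,\epsilon,p$. Constants $c>0$, and those in $O(\cdot)$, may depend on $\beta$. We draw sites as the unit squares of $\Z^2$ and call their sides \emph{bonds}. The rectangle $[0,a]\times[0,b]$ is $\Lambda_{a,b}$, and $\pi_{a,b}$ is its measure. A superscript, as in $\pi^j_\Lambda$, denotes constant boundary conditions.

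\subsection{Level lines and monotonicity}
The $j$ level lines are the loops formed by the bonds between $\{\phi\geq j\}$ and $\{\phi<j\}$, where four bonds at a vertex are split along the northeast diagonal. A loop is an \emph{up-loop} if $\{\phi\geq j\}$ is on its inner side, and a \emph{down-loop} otherwise. The outermost $j$ up-loops have disjoint, nonadjacent interiors, and so do the outermost $j$ down-loops. Under $\pi_\Lambda$, for $j\geq 1$, every site with $\phi\geq j$ is inside a $j$ up-loop. A site with $\phi<j$ that is inside a $j$ up-loop is also inside a $j$ down-loop.

For a set $\cA$ of height functions let $Z(\cA)=\sum_{\phi\in\cA}\exp(-\beta\sum_{x\sim y}|\phi_x-\phi_y|^p)$. These weights satisfy the FKG lattice condition. So our measures satisfy FKG, and they increase with the boundary conditions, floors and ceilings. In particular $\pi_\Lambda$ increases with $\Lambda$. The four functions theorem \cite{AD78} gives
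\begin{equation}\label{eq:AD}
Z(\cA)Z(\cB)\leq Z(\cA\vee\cB)\,Z(\cA\wedge\cB)\,,
\end{equation}
where $\cA\vee\cB=\{\phi\vee\psi:\phi\in\cA,\psi\in\cB\}$, and similarly for $\wedge$.

We quote two results about the model. The first concerns large deviations.

\begin{theorem}[\cite{CLMST16,LMS16,CL25}]\label{thm:LD}
There is $c>0$ such that, for large $h$,
\[
q_h^{1+o(1)}\leq q_{h+1}\leq e^{-\beta}q_h\,,\qquad \sup_{y\neq o}\hatpi_\infty(\phi_y\geq h\mid\phi_o\geq h)\leq e^{-h^c}\,.
\]
If $p>1$ then also $q_{h+1}\leq e^{-h^c}q_h$.
\end{theorem}

For $p>1$ see \cite[Thms.~2.5 and~7.1]{CL25}; the last inequality lets one pass from $\{\phi=h\}$ there to $\{\phi\geq h\}$. For $p=1$, $e^{4\beta h}q_h$ has a positive limit \cite[\S2.1]{CLMST16}. The two-point bound is then the Peierls estimate, since raising two sites to height $h$ costs energy at least $6\beta h$. Note that $\log N=O(h^p)$, so $e^{h^c}$ exceeds every power of $m$.

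The second result concerns level $h-1$ in a subcritical box. For a rectangle $\Lambda$, let $\Lambda^{(\rho)}$ be the set of sites at distance more than $\rho$ from $\partial\Lambda$ and outside the four corner squares of side $N/2$. Let $\cU_\rho(\Lambda)$ be the increasing event that each site of $\Lambda^{(\rho)}$ is inside an $(h-1)$ up-loop.

\begin{theorem}[\cite{CLMST16,CL25,CHKS26}]\label{thm:lower-line}
Let $\Lambda$ be a square of even side length in $[2\beta N,3\beta N]$.
\begin{enumerate}
\item If $\rho=N^{2/5}$ then $\pi_\Lambda(\cU_\rho(\Lambda))\to1$. For $p>1$ this holds with some $\rho=o(N^{1/3})$.
\item For $p=1$ there is $\rho=O(N^{1/3})$ with $\pi_\Lambda(\cU_\rho(\Lambda))\geq\exp(-O(N^{1/3}))$.
\end{enumerate}
\end{theorem}

In such a box the top level line is at height $h-1$ with high probability. For $p>1$, \cite[Thm.~4.4 and \S7]{CL25} shows that it encloses all sites at distance more than $q_{h-1}^{-1/3}(\log N)^{O(1)}$ from the boundary and more than $O(1/q_{h-1})$ from the corners. By Theorem~\ref{thm:LD}, these distances are $o(N^{1/3})$ and $o(N)$. For $p=1$, its limit shape differs from the square only within distance $N/4$ of the corners \cite[Thm.~2]{CLMST16}. Along the flat parts, its maximal distance from the boundary is $O(N^{1/3}\log^{2/3}N)$ in probability, and on any given interval of length $N^{2/3}$ it is $O(N^{1/3})$ with probability at least $\frac34$ \cite[Thm.~2 and Cor.~3]{CHKS26}. Item (2) follows by FKG over the $O(N^{1/3})$ intervals.

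\subsection{Contours, cluster expansion, Wulff shape}\label{sec:contours}
View $\nabla\phi$ as a flow: its value on an oriented bond is the height on the left minus the height on the right. A \emph{contour} (a disagreement polymer in \cite{CL25}) is a divergence-free integer flow $\gamma$ with finite connected support. An \emph{open contour} from $u$ to $v$ is defined likewise, with one unit entering at $u$ and leaving at $v$. Put
\[
|\gamma|=\sum_e|\gamma(e)|\,,\qquad E(\gamma)=\beta\sum_e|\gamma(e)|^p\geq\beta|\gamma|\,.
\]
Each $\gamma$ is traced by an Euler trail of $|\gamma|$ \emph{steps}, so at most $4^n$ contours of length $n$ start at a given vertex.

A closed contour is the gradient of a finitely supported function $\chi_\gamma$. Its \emph{faces} are the components of $\R^2\setminus\gamma$, and $\hull(\gamma)$ is the union of the bounded ones. For a face or a hull $D$, let $D^\circ$ be the set of its sites that do not touch $\gamma$. A contour of $\phi$ is \emph{external} if it lies in the hull of no other. It is \emph{small} if its diameter is at most $m$, and $\fS$ is the event that all contours are small. We often use the isoperimetric inequality $\sum_x|f_x|\leq\frac1{16}(\sum_e|\nabla f(e)|)^2$ for finitely supported integer $f$.

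If $V^c$ is connected, then $\hatpi_V$ is the law of $\sum_\gamma\chi_\gamma$ for a family of vertex-disjoint contours with hulls in $V$, chosen with weight $\prod e^{-E(\gamma)}$. We take this as the definition of $\hatpi_V$ for every finite $V$. Given that $\gamma$ is an external contour, the other contours are independent in its different faces $D$, with laws $\hatpi_{V\cap D^\circ}$.

For activities $0\leq z(\gamma)\leq2e^{-E(\gamma)}$ in a finite volume, the cluster expansion \cite{KP86} gives
\begin{equation}\label{eq:CE}
\log\sum_{\text{families}}\ \prod z(\gamma)=\sum_C\Phi_z(C)\,,\qquad|\Phi_z(C)|\leq e^{-(\beta-c_0)|C|}\,.
\end{equation}
Here a \emph{cluster} $C$ is a connected union of supports of contours, $|C|$ is its number of bonds, and $\Phi_z(C)$ depends only on the activities of the contours in $C$. Write $\Phi$ for the case $z=e^{-E}$. For an open or closed contour put
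\[
W(\gamma)=\exp\Big(-E(\gamma)-\sum_{C\text{ meets }\gamma}\Phi(C)\Big)\,.
\]
If $m\leq|\gamma|\leq N^2$, $\gamma$ is not small, and the $m$-neighborhood of $\hull(\gamma)$ lies in $V$, then \eqref{eq:CE} gives
\begin{equation}\label{eq:W}
\hatpi_V(\gamma\text{ is an external contour})=(1+o(1))W(\gamma)\,.
\end{equation}

The surface tension is the exponential decay rate of $\sum_{\gamma:0\to x}W(\gamma)$, and it is the support function of the Wulff shape (cf.\ \cite[\S2.2]{CL26}). Equivalently, $\cW$ is the closure of the set of $\theta\in\R^2$ with
\begin{equation}\label{eq:wulff}
\sum_x\sum_{\gamma:0\to x}W(\gamma)e^{\theta\cdot x}<\infty\,.
\end{equation}
It is convex, has the symmetries of $\Z^2$, and meets the first axis in $[-\tau_0,\tau_0]$.

\section{The effect of the floor}\label{sec:floor}

In this section we estimate the probability that a surface with only small contours respects a floor or a ceiling. A \emph{constraint} $I$ assigns to each site one of the sets $\Z$, $[-j,\infty)$ or $(-\infty,j]$, with $j=h+O(1)$. Let $\sfC_I$ be the event that $\phi_x\in I_x$ for all $x$.

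\begin{lemma}\label{lem:energy}
Let $\sfE_j$ be the least energy of a finitely supported $f$ with $f_o\geq j$. If $j=h+O(1)$, then $\sfE_j\geq0.99\log N$, and $\hatpi_V(|\phi_x|\geq j)\leq N^{-0.96}$ for all $V$ and $x$.
\end{lemma}

\begin{proof}
The height at $x$ is determined by the family of contours whose hulls contain $x$. This family equals a given nonempty $\cK$ with probability at most $e^{-E(\cK)}$ under $\hatpi_V$, and, by \eqref{eq:CE}, at least $e^{-E(\cK)-|\cK|}$ under $\hatpi_\infty$. Taking the contours of a minimizer, we get $e^{-(1+1/\beta)\sfE_j}\leq\hatpi_\infty(\phi_o\geq j)=N^{-1+o(1)}$. This is the first claim. There are at most $e^{c_0n}$ such families of total length $n$, so $\hatpi_V(|\phi_x|\geq j)\leq e^{-0.98\sfE_j}\sum_\cK e^{-0.02\beta|\cK|}\leq N^{-0.96}$.
\end{proof}

\begin{proposition}\label{prop:floor}
There are numbers $\xi_j=(1+o(1))\hatpi_\infty(\phi_o>j)$ such that, whenever $|V|\leq N^3$,
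\[
\hatpi_V(\sfC_I\cap\fS)=\exp\Big(-\sum_{x\in V}\zeta_x+O(N^{-10})\Big)\,,
\]
where $\zeta_x\in[0,N^{-0.95}]$ depends only on $V$ and $I$ within distance $2m$ of $x$. If this neighborhood lies in $V$ and $I$ is constant on it, then $\zeta_x=\xi(I_x)$, where $\xi(\Z)=0$ and $\xi([-j,\infty))=\xi((-\infty,j])=\xi_j$. Moreover, $\hatpi_V(\phi_x\neq0\mid\sfC_I\cap\fS)\leq\frac1{20}$.
\end{proposition}

\begin{proof}
For a small contour $\kappa$ with hull $H\subset V$, let
\[
z(\kappa)=e^{-E(\kappa)}\,\frac{\hatpi_{H^\circ}(\phi+\chi_\kappa\in I\text{ on }H)}{\hatpi_{H^\circ}(\phi\in I\text{ on }H)}\,,
\]
and let $z=0$ for all other contours. By Lemma~\ref{lem:energy} and a union bound, $z\leq2e^{-E}$. Sum over the external contours and iterate inside their hulls, as in Pirogov--Sinai theory. This shows that the total weight of $\sfC_I\cap\fS$ is the partition function with activities $z$, and that the external contours have the same law in both models. Summing $z(\kappa)$ over the hulls that contain $x$ gives the last claim.

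We have $\hatpi_V(\fS)\geq1-N^{-20}$. Impose the constraints one site at a time, in lexicographic order. Imposing the one at $x$ changes $z(\kappa)$ only if $x\in\hull(\kappa)$. By \eqref{eq:CE}, the resulting decrease in the logarithm of the partition function is determined, up to $O(N^{-20})$, by $V$ and $I$ within distance $2m$ of $x$. Let $\zeta_x$ be its value when $V$ is cut down to this neighborhood. Lemma~\ref{lem:energy} gives $\zeta_x\leq N^{-0.95}$.

Let $\xi_j$ be the value of $\zeta_x$ in the bulk for $I\equiv[-j,\infty)$. The symmetry $\phi\mapsto-\phi$ gives the same value for $(-\infty,j]$. Up to $O(N^{-20})$, $1-e^{-\xi_j}$ is the $\hatpi_\infty$-probability of $\{\phi_o<-j\}$ given that $\phi\geq-j$ at $O(m^2)$ other sites. By Theorem~\ref{thm:LD} and a union bound, this is $(1+o(1))\hatpi_\infty(\phi_o<-j)$.
\end{proof}

In particular, if $P$ is the number of bonds across which $\one_V$ or $I\one_V$ changes, then
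\begin{equation}\label{eq:floor}
\log\hatpi_V(\sfC_I\cap\fS)=-\sum_{x\in V}\xi(I_x)+O(N^{-0.9}P)\,.
\end{equation}
The next bound is a version of the Peierls estimates of \cite{CLMST16,LMS16}. The \emph{frame} $F$ of a rectangle $\Lambda$ is the set of sites outside $\Lambda$ and within distance $\sqrt N$ of it.

\begin{corollary}\label{cor:peierls}
Let $I=[-j,\infty)$ on a rectangle $\Lambda$, let $I$ be a constant ceiling or $\Z$ on its frame, and let $I=\Z$ elsewhere. If $|V|\leq N^3$ then, for every contour $\kappa$,
\[
\hatpi_V(\kappa\text{ is external}\mid\sfC_I)\leq\exp\big(-(\beta-1)|\kappa|+\xi_j|\hull(\kappa)\cap\Lambda|\big)\,.
\]
If there is no ceiling, $\hull(\kappa)$ may be replaced by $\{\chi_\kappa\geq1\}$. If $\xi_j|V\cap\Lambda|^{1/2}\leq3\beta$, then $\hatpi_V(\fS\mid\sfC_I)\geq1-N^{-10}$.
\end{corollary}

\begin{proof}
Deleting $\kappa$ and resampling the inside bounds the probability by
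\[
e^{-E(\kappa)}\prod_D\frac{\hatpi_{D^\circ}(\phi+\chi_\kappa\in I\text{ on }D)}{\hatpi_{D^\circ}(\phi\in I\text{ on }D)}\,,
\]
where $D$ runs over the bounded faces. Bound the numerators by $1$ and the denominators by \eqref{eq:floor}. The hull has $O(\sqrt N|\kappa|)$ sites in $F$, and these contribute $o(|\kappa|)$. Without a ceiling, the faces with $\chi_\kappa\leq0$ give factors at most $1$. Under the last hypothesis, isoperimetry gives $\xi_j|\hull(\kappa)\cap\Lambda|\leq\frac34\beta|\kappa|$, and we sum over the $\kappa$ that are not small.
\end{proof}

Apply \eqref{eq:floor} and Corollary~\ref{cor:peierls} to the box in \eqref{eq:Lstar}. Together with Theorem~\ref{thm:LD}, this gives
\begin{equation}\label{eq:Delta}
\Delta=\xi_{h-1}-\xi_h+O(N^{-1.8})=(1+o(1))/N\,,\qquad\xi_h\leq2e^{-\beta}\Delta\,.
\end{equation}

\section{The random walk representation}\label{sec:walk}

\subsection{Renewal structure}
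Let $t(x)=x_1+x_2$. A step is \emph{forward} if it increases $t$, and \emph{backward} otherwise. As in \cite{DKS92,IST15}, we first make the interaction in $W$ nonnegative. Let $\sfv(\cdot)$ denote the vertex set and $c_\Phi=\sum_{C\ni0}|\Phi(C)|$. For $C$ meeting $\gamma$ put $\Phi^+(C,\gamma)=|\Phi(C)|\,|\sfv(C)\cap\sfv(\gamma)|-\Phi(C)\geq0$. Then
\begin{equation}\label{eq:animals}
W(\gamma)=\sum_\cC e^{-E(\gamma)-c_\Phi|\sfv(\gamma)|}\prod_{C\in\cC}\big(e^{\Phi^+(C,\gamma)}-1\big)\,,
\end{equation}
where $\cC$ runs over the finite sets of clusters that meet $\gamma$.

An \emph{animal} is such a pair $\Gamma=(\gamma,\cC)$, with $\gamma$ open from $u$ to $v$. Its weight $W(\Gamma)$ is $e^{c_\Phi}$ times its term in \eqref{eq:animals}. Put $X=v-u$, $T=t(X)$ and $\|\Gamma\|=|\gamma|+\sum_{C\in\cC}|C|$. Let $n_+$ and $n_-$ count its forward and backward steps. At most $e^{c_0n}$ animals of size $n$ start at a given vertex.

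A vertex $z$ of $\gamma$ with $t(u)<t(z)<t(v)$ is a \emph{cut point} if the line $\{t=t(z)\}$ contains no other vertex of $\gamma$ and meets no $C\in\cC$. The cut points split $\Gamma$ into \emph{pieces}, and $W(\Gamma)$ is the product of their weights. All pieces but the first and the last are \emph{irreducible}: they have no cut point and, apart from their two endpoints, lie strictly between the levels of these endpoints.

\begin{lemma}\label{lem:gap}
If $\Gamma$ has no cut point and is not a single forward step, then
\[
W(\Gamma)e^{(\beta+1)n_++n_-}\leq e^{-(\beta/5-c_0)\|\Gamma\|}\,.
\]
\end{lemma}

\begin{proof}
Put $d=n_-+\sum_C|C|$, so that $d\geq1$. The left side is at most $e^{-\beta d+c_0\|\Gamma\|}$. Each of the levels strictly between $t(u)$ and $t(v)$ meets a cluster or is visited twice by the trail. In the second case it contains an endpoint of a backward step. Hence $T\leq1+2n_-+\sum_C|C|$. Since $|\gamma|=T+2n_-$, we get $\|\Gamma\|\leq1+4d\leq5d$.
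\end{proof}

Let $G(\theta)=\sum W(\Gamma)e^{\theta\cdot X}$, summed over the irreducible animals starting at $0$. By Lemma~\ref{lem:gap}, $G$ is analytic on $(-1,\beta+1)^2$, and there it differs from $e^{-\beta}(e^{\theta_1}+e^{\theta_2})$ by an amount that tends to $0$ as $\beta\to\infty$. It is strictly increasing in the direction $(1,1)$. The sums over the first and the last piece also converge, so on this square \eqref{eq:wulff} holds if and only if $G(\theta)<1$.

Thus $\partial\cW$ is the analytic curve $\{G=1\}$ in a neighborhood of the first quadrant. Parametrize its arc in that quadrant as $\theta(s)$, where $s=\theta_1-\theta_2\in[-\tau_0,\tau_0]$. Set $\theta(s)=\theta(\pm\tau_0)$ for $\pm s\geq\tau_0$. As $\beta\to\infty$ we have $\tau_0-\beta\to0$ and $\tau_0-\theta_1(0)\to\log2$. Hence $2(\beta-1)\leq\sqrt{|\cW|}\leq2\tau_0$. With $r=\tau_0/\Delta$, and using \eqref{eq:Delta},
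\begin{equation}\label{eq:constants}
|\Delta L_*-4\beta|\leq4\,,\qquad\xi_{h-1}L_*\leq4\beta+5\,,\qquad r\leq0.26L_*\,.
\end{equation}

For $\theta$ on the arc, $\P_\theta(\Gamma)=W(\Gamma)e^{\theta\cdot X}$ is a probability distribution, and $\E_\theta X=\nabla G(\theta)$ is normal to $\partial\cW$. At $\theta=(\tau_0,0)$, the symmetry of $\cW$ gives $\E_\theta X_2=0$. Expanding $G$ to second order there gives $\sigma^2=\E_\theta X_2^2/\E_\theta T$.

\subsection{The area as a line integral}
Call $\Lambda=\Lambda_{a,b}$ \emph{near-critical} if $a,b=(1+o(1))L_*$. Define
\[
\cF(a,b)=\Delta(a-2r)(b-2r)-|\cW|/\Delta\,.
\]
Then $\cF(L_*,L_*)=0$, and $\partial_a\cF=\Delta b-2\tau_0=\sfw_1/2+o(1)$ for near-critical rectangles.

A \emph{cut} of a closed contour $\gamma$ is a pair of lines, one vertical and one horizontal, passing within $L_*/20$ of the center of $\Lambda$. We require that $\gamma$ cross each of them exactly twice, counterclockwise, within $L_*/20$ of the two sides of $\Lambda$ that the line meets. The two lines meet in a face $D_0$ on which $\chi_\gamma=1$. The other bounded faces are \emph{bubbles}, and $\sfB$ denotes their union.

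The cut divides the plane into four quadrants. Rotate each of them to the southeast position and put its corner of $\Lambda$ at the origin. Its part of $\Lambda$ is then $[-a',0]\times[0,b']$. In these coordinates define
\[
\vartheta(x)=\theta(-\Delta t(x))\,.
\]
Let $\Sigma$ be the union over the four quadrants of the strips $\{|t|<r\}$. Since $\theta_1(s)-\theta_2(s)=s$ on the arc, the curl of $\vartheta$ is $\Delta\one_\Sigma$. We write $\int_\gamma\vartheta$ for the line integral.

\begin{lemma}\label{lem:stokes}
For a closed contour with a cut,
\[
\Delta|D_0\cap\Lambda|=\cF(a,b)+\int_\gamma\vartheta-\Delta|\Lambda\setminus(\Sigma\cup D_0)|-\Delta|(\Sigma\cap D_0)\setminus\Lambda|-\Delta\int_{\Sigma\cap\sfB}\chi_\gamma\,.
\]
\end{lemma}

\begin{proof}
On the two lines, $\one_\Lambda-\chi_\gamma$ is supported where $|t|\geq r$, and there $\vartheta$ is perpendicular to the line. So Stokes' formula in each quadrant gives
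\[
\int_{\partial\Lambda}\vartheta-\int_\gamma\vartheta=\Delta\int_\Sigma(\one_\Lambda-\chi_\gamma)\,.
\]
An eighth of $\cW$ has area $\int_0^{\tau_0}\theta_2(s)\,ds$, so $\int_0^{\tau_0}\theta_1(s)\,ds=|\cW|/8+\tau_0^2/2$. One quadrant therefore contributes $\tau_0(a'+b'-2r)+(|\cW|/4+\tau_0^2)/\Delta$ to $\int_{\partial\Lambda}\vartheta$. Summing, $\int_{\partial\Lambda}\vartheta=\Delta ab-\cF(a,b)$. Now substitute $\chi_\gamma=\one_{D_0}+\chi_\gamma\one_\sfB$.
\end{proof}

\subsection{The effective random walk}
In the coordinates above, let $y(t)=(\tau_0-\theta_1(-\Delta t))/\Delta$ for $t\leq r$, and $y(t)=t$ for $t\geq r$. The curve $x_2=y(t(x))$ runs along the bottom of $\Lambda$, then along a Wulff arc, and then up the right side. Let $Y(x)=x_2-y(t(x))$. When $|t(x)|\geq r$, this is the signed distance from $x$ to the corresponding side of $\Lambda$, positive inside. Since $\theta'(s)\cdot\E_{\theta(s)}X=0$, we have $y'(t(x))=\E_{\vartheta(x)}X_2/\E_{\vartheta(x)}T$. Both $y'$ and $\vartheta$ are Lipschitz with constant $O(\Delta)$.

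Call a function $g$ of irreducible animals \emph{admissible} if $0\leq g(\Gamma)\leq e^{\beta\|\Gamma\|/100}$ and
\[
\sup_x\sum_\Gamma W(\Gamma)e^{\int_{x+\Gamma}\vartheta}\,|g(\Gamma)-1|\,\|\Gamma\|^2=O(N^{-0.8})\,.
\]
Let $(S_i)$ be the Markov chain that, from $x$, picks $\Gamma$ with probability proportional to $W(\Gamma)e^{\int_{x+\Gamma}\vartheta}g(\Gamma)$ and moves to $x+X(\Gamma)$.

\begin{lemma}\label{lem:walk}
For admissible $g$, the normalizing constants of this chain are $1+O(N^{-0.8})$, and the sizes of its pieces have uniformly exponential tails. Fix $K$, start the chain at $x$, and let $i(u)$ be the last index with $t(S_i)\leq t(x)+u\Delta^{-2/3}$. Uniformly in $x$, the law of $\Delta^{1/3}(Y(S_{i(u)})-Y(x))$, $0\leq u\leq K$, is within $o(1)$ of that of a Brownian motion, in the Prokhorov metric. Its variance per unit time lies in a fixed compact subset of $(0,\infty)$, and equals $\sigma^2$ if $|t(x)|\geq r$.
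\end{lemma}

\begin{proof}
Both coordinates of $\vartheta$ lie in $[0,\tau_0]$, so Lemma~\ref{lem:gap} gives the exponential tails. Also $\int_{x+\Gamma}\vartheta=\vartheta(x)\cdot X+O(\Delta\|\Gamma\|^2)$. Hence the weights at $x$ differ from $\P_{\vartheta(x)}$ by $O(N^{-0.8})$, even after they are multiplied by $\|\Gamma\|^2$ and summed.

The increment of $Y$ is $X_2-y'T+O(\Delta T^2)$, so its mean is $O(N^{-0.8})$. Over $O(N^{2/3})$ steps the total drift is $o(1)$, and $\vartheta$ changes by $o(1)$. The law of large numbers for $t(S_i)$ and the martingale invariance principle give the claim, with variance $\E_{\vartheta(x)}(X_2-y'T)^2/\E_{\vartheta(x)}T$. This is positive because both single steps have probability bounded below.
\end{proof}

We need some standard facts about a Brownian motion $B$ of variance $\sigma^2$. The lowest Dirichlet eigenvalue of $-\frac{\sigma^2}2\partial_y^2+y$ on $(0,\infty)$ is $\lambda_1$. Put $U_M(y)=\min(M,y^++My^-)$. The bottom of the spectrum of $-\frac{\sigma^2}2\partial_y^2+U_M$ on $\R$ increases to $\lambda_1$ as $M\to\infty$, and it also governs the decay of the semigroup on $L^\infty$ \cite[\S B.5]{Sim82}. So for every $\eta>0$ there are $K,M$ with
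\begin{equation}\label{eq:BM-upper}
\sup_y\E_y\,e^{-\int_0^KU_M(B_u)\,du}\leq e^{-(\lambda_1-\eta)K}\,.
\end{equation}
Next let $\cA=\{0<B_u<M\text{ for all }u\leq K,\ 1<B_K<2\}$. For every $\eta>0$ there are (other) $K,M$ with
\begin{equation}\label{eq:BM-lower}
\inf_{y\in[1,2]}\E_y\big[e^{-\int_0^KB_u\,du};\cA\big]\geq e^{-(\lambda_1+\eta)K}\,,\qquad\inf_{y\in[1,2]}\P_y(\cA)\geq e^{-\eta K}\,,
\end{equation}
where the second bound holds for all variances in a given compact subset of $(0,\infty)$. Indeed, for $M=\infty$ and large $K$ the left sides have order $e^{-\lambda_1K}$ and $K^{-3/2}$, and one then takes $M$ large.

\section{The odds of the new layer}\label{sec:odds}

Let $\sfn(\phi)$ be the number of sites with $\phi\geq h$. Define the two phases
\[
\Omega^-=\{\sfn\leq\tfrac15L_*^2\}\,,\qquad\Omega^+=\{\sfn\geq\tfrac45L_*^2\}\,.
\]
Call a loop \emph{giant} if it encloses at least $(1-\epsilon)L_*^2$ sites. Let $\cE$ be the increasing event that there is a giant $h$ up-loop. This section proves the following two estimates.

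\begin{proposition}\label{prop:upper}
For every near-critical rectangle,
\[
\log\frac{\pi_{a,b}(\cE)}{\pi_{a,b}(\Omega^-)}\leq\cF(a,b)-(2\sfw_1\lambda_1-o(1))N^{1/3}\,.
\]
\end{proposition}

\begin{proposition}\label{prop:lower}
For every near-critical square $\Lambda$ of side $L\leq L_*$, and every $\rho\leq N^{2/5}$,
\[
\log\pi_\Lambda(\Omega^+)\geq\log\pi_\Lambda(\cU_\rho(\Lambda))+\cF(L,L)-O(\rho)-(2\sfw_1\lambda_1+o(1))N^{1/3}\,.
\]
\end{proposition}

\subsection{Preliminary lemmas}
In the next two lemmas, $\Lambda$ is any rectangle with sides at most $(1+o(1))L_*$.

\begin{lemma}\label{lem:loops}
Let $\fL_1,\ldots,\fL_n$ be loops with disjoint, nonadjacent interiors. The $\pi_\Lambda$-probability that they are all $j$ down-loops is at most $\exp(-\frac{\epsilon\beta}3\sum|\fL_i|)$. If none is giant, the same bound holds for the probability that they are all $h$ up-loops.
\end{lemma}

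\begin{proof}
For down-loops, add $1$ to the heights in the interiors. This is injective and lowers the energy by at least $\beta\sum|\fL_i|$.

For up-loops, let $A_i$ be the interior of $\fL_i$. Consider the event that $\phi\geq h$ on the inner side, and $\phi<h$ on the outer side, of every bond of the loops. Condition on it, on the heights along the inner sides, and on the heights outside $\bigcup A_i$. By monotonicity and \eqref{eq:floor}, we have $\phi\geq1$ on $\bigcup A_i$ with probability at least $\exp(-\sum_i(\xi_{h-1}|A_i|+|\fL_i|))$. When this happens we may subtract $1$ on $\bigcup A_i$. So the probability in question is at most $\exp(\sum_i(\xi_{h-1}|A_i|-(\beta-1)|\fL_i|))$. Finally, $|A_i|\leq\sqrt{1-\epsilon}\,L_*|\fL_i|/4$, and \eqref{eq:constants} concludes the proof.
\end{proof}

\begin{lemma}\label{lem:phases}
We have $\pi_\Lambda(\cE\triangle\Omega^+)+\pi_\Lambda(\cE^c\triangle\Omega^-)\leq e^{-cN}$.
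\end{lemma}

\begin{proof}
Let $A$ be the total area of the outermost $h$ up-loops that are not giant, or that of the outermost $h$ down-loops. For a loop $\fL$ of area $A_\fL$ put $f(\fL)=e^{A_\fL/L_*}-1\leq e^{|\fL|}A_\fL/L_*$. Expanding $e^{A/L_*}=\prod(1+f(\fL))$ and using Lemma~\ref{lem:loops},
\[
\E\,e^{A/L_*}\leq\exp\Big(\sum_\fL f(\fL)e^{-\epsilon\beta|\fL|/3}\Big)\leq e^{L_*/100}\,.
\]
So both areas are at most $L_*^2/10$, except with probability $e^{-cN}$. In that case $\cE^c$ implies $\Omega^-$, and $\cE$ implies $\Omega^+$.
\end{proof}

\subsection{Upper bound}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Fix $\eta>0$, and take $K,M$ from \eqref{eq:BM-upper}.

\step1{A comparison measure}
Let $\Lambda$ be the given rectangle enlarged by one layer of sites, and let $a,b$ now denote its sides. This changes $\cF$ by $O(1)$. Let $F$ be the frame of $\Lambda$ and $V$ the concentric square of side $20L_*$. Fix $j_0$ so large that
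\[
\Delta':=\xi_{h-j_0-1}-\xi_{h-j_0}\geq M\Delta\,,
\]
which is possible by Theorem~\ref{thm:LD}. Let $I$ be $[-(h-1),\infty)$ on $\Lambda$, $(-\infty,h-j_0]$ on $F$, and $\Z$ elsewhere. Let $\nu$ be the law of $h-1+\phi$ for $\phi\sim\hatpi_V(\cdot\mid\sfC_I)$.

Under $\nu$ the added layer is nonnegative, so $\nu$ dominates the original measure on the original rectangle. By Proposition~\ref{prop:floor} and Markov's inequality, given $\fS$ at most $L_*^2/5$ sites of $\Lambda$ reach height $h$ with probability at least $\frac12$. It therefore suffices to bound $\nu(\cE')/\nu(\fS)$, where $\cE'$ is the event that some $h$ up-loop $\fL$ encloses at least $(1-\epsilon)L_*^2$ sites of $\Lambda$.

\step2{The geometry of the giant contour}
By \eqref{eq:floor} and \eqref{eq:constants}, $\hatpi_V(\sfC_I\cap\fS)\geq e^{-(4\beta+6)L_*}$. Under $\hatpi_V$, the contours of diameter at least $L_*/2$ have total length more than $(4+\epsilon)L_*$ with probability at most $e^{-(\beta-c_0)(4+\epsilon)L_*}$. So this event contributes at most $e^{-L_*}$ to our ratio, which is negligible since $\cF(a,b)=o(N)$. On the rest of $\cE'$, the contour $\gamma$ containing $\fL$ is the only one of such diameter. It is thus external, and $|\gamma|\leq(4+\epsilon)L_*$.

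Call a column of sites \emph{good} if its axis is within $L_*/20$ of the center, and:
\begin{enumerate}
\item exactly two steps of $\gamma$ cross its axis;
\item $\fL$ encloses at least $(1-200\epsilon)L_*$ of its sites in $\Lambda$;
\item the clusters that meet both $\gamma$ and its axis have $\sum|\Phi(C)|\leq500$.
\end{enumerate}
The loop $\fL$ crosses at least $(1-2\epsilon)L_*$ columns twice, and as many rows, which leaves at most $9\epsilon L_*$ further steps. This bounds the number of columns where (2) holds and (1) fails. By Markov's inequality, (2) and (3) each fail for at most $L_*/100$ columns. So there are at least $L_*/20$ good columns, and likewise good rows.

In a good column the two steps belong to $\fL$. They are within $c_0\epsilon L_*$ of the top and bottom of $\Lambda$, by (2) and the bound on the number of steps. Hence any good column and good row form a cut. Removing the four crossing bonds leaves one open contour $\gamma_k$ in each quadrant. These have at most $c_0\epsilon L_*$ backward steps in total, and by (3), $W(\gamma)\leq e^{O(1)}\prod_{k=1}^4W(\gamma_k)$.

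\step3{The weight of the giant contour}
Given that $\gamma$ is external, drop the constraints in the bubbles. Corollary~\ref{cor:peierls} shows that all contours are small with conditional probability $1-o(1)$ in the two remaining faces. Indeed, the outer face has at most $2\epsilon L_*^2$ sites in $\Lambda$, and in $D_0$ the floor has rate $\xi_h\leq2e^{-\beta}\Delta$. By \eqref{eq:W}, \eqref{eq:floor} and \eqref{eq:Delta},
\[
\frac{\nu(\gamma\text{ is external})}{\nu(\fS)}\leq W(\gamma)\exp\Big(\Delta|D_0\cap\Lambda|-\Delta'|D_0\cap F|+\sum_{x\in\sfB}\xi(I_x)+O(N^{0.2})\Big)\,.
\]

Expand each $W(\gamma_k)$ into animals. Every bubble is a face of a single piece, since it cannot cross the cut or the line through a cut point. Consider a piece with $n_-$ backward steps. A bond that borders one of its bubbles lies on a cycle, so there is a backward step between the same two levels of $t$. Between two consecutive levels, forward steps outnumber backward ones by at most one. So these bonds carry at most $3n_-$ steps.

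By isoperimetry, the bubbles of the piece have area at most $n_-^2$, and $\int|\chi_\gamma|$ over them is at most $3n_-^2$. They also have $O(\sqrt N\,n_-)$ sites in $F$. Since $n_-\leq c_0\epsilon L_*$, their total contribution to $\sum_\sfB\xi(I_x)+\Delta\int_\sfB|\chi_\gamma|$ is at most $\log g(\Gamma)$, where
\[
g(\Gamma)=\exp\min\big(N^{-0.9}\|\Gamma\|^2,\ \beta\|\Gamma\|/100\big)\,.
\]
This $g$ is admissible by Lemma~\ref{lem:gap}. Put $\cP=\Delta|\Lambda\setminus(\Sigma\cup D_0)|+\Delta'|D_0\cap F|$. Lemma~\ref{lem:stokes} now gives
\begin{equation}\label{eq:upper-main}
\frac{\nu(\gamma\text{ is external})}{\nu(\fS)}\leq e^{\cF(a,b)-\cP+O(N^{0.2})}\prod_{k=1}^4\ \sum_{\text{animals on }\gamma_k}\ \prod_{\text{pieces }\Gamma}W(\Gamma)e^{\int_\Gamma\vartheta}g(\Gamma)\,.
\end{equation}

\step4{Summation}
There are polynomially many choices for the cut and its crossings, and each quadrant has $O(N)$ pieces. By Lemmas~\ref{lem:gap} and~\ref{lem:walk}, the product in \eqref{eq:upper-main} sums over $\gamma$ to at most $e^{O(N^{0.2})}$. The terms with a piece of size more than $\sqrt N$ sum to at most $e^{-c\sqrt N}$, so we may discard them.

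If every good column, or every good row, has a crossing farther than $\sqrt N$ from $\partial\Lambda$, then each of them adds at least $c\Delta\sqrt N$ to $\cP$. In that case $\cP\geq c\sqrt N$, and we may discard $\gamma$ as well. So we can choose the cut with all four crossings within $\sqrt N$ of $\partial\Lambda$.

In each quadrant, pack disjoint intervals $J$ of length $K\Delta^{-2/3}$ into $[-a'+9\sqrt N,-r]\cup[r,b'-9\sqrt N]$. Let $\Gamma_i$ be a piece from $S_{i-1}$ to $S_i$ whose levels lie in $J$, and consider a line $\{t=\text{const}\}$ through it. Within the quadrant, the points of this line with $Y<Y(S_{i-1})-\|\Gamma_i\|$ are in the outer face. Those with $Y>Y(S_{i-1})+\|\Gamma_i\|$ are in $D_0$. Since $\Delta'\geq M\Delta$, and the width of $F$ is much larger than $N^{1/3}$, we get $\cP\geq\sum_J\cP_J$ for
\[
\cP_J=\Delta^{2/3}\sum_{\Gamma_i\text{ in }J}T(\Gamma_i)\min_{|y-Y(S_{i-1})|\leq\|\Gamma_i\|}U_M(\Delta^{1/3}y)\,.
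\]
The chain enters $J$ within $\sqrt N=o(\Delta^{-2/3})$ of its left end. By Lemma~\ref{lem:walk} and \eqref{eq:BM-upper}, the expectation of $e^{-\cP_J}$, given the chain up to that moment, is at most $e^{-(\lambda_1-2\eta)K}$. The intervals have total length $2(a+b)-8r-o(N)=(2\sfw_1+o(1))/\Delta$. So the sum of \eqref{eq:upper-main} is at most
\[
\exp\big(\cF(a,b)-(2\sfw_1+o(1))(\lambda_1-2\eta)N^{1/3}\big)\,.
\]
As $\eta$ was arbitrary, this proves the proposition.
\end{proof}

\subsection{Lower bound}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Fix $\eta>0$, and take $K,M$ from \eqref{eq:BM-lower}.

\step1{Reduction to a sum over contours}
Reveal the outermost $(h-1)$ up-loops from the outside. The unrevealed set $D$ has connected complement and boundary values at least $h-1$. On $\cU_\rho(\Lambda)$ it contains $\Lambda^{(\rho)}$, up to a margin of width $2$. By monotonicity it suffices to bound $\pi_D^{h-1}(\Omega^+)$ from below for every such $D$.

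Let $\cE''$ be the event that some external contour $\kappa$ has $\chi_\kappa\geq1$ on at least $(1-\epsilon)L_*^2$ sites. There is at most one such $\kappa$. Given $\kappa$, each of these sites has height at least $h$ with probability at least $0.99$, by monotonicity. So $\pi^{h-1}_D(\Omega^+\mid\cE'')\geq\frac12$. By Corollary~\ref{cor:peierls} and \eqref{eq:constants}, $\pi_D^{h-1}(\cE''\cup\fS)=1-o(1)$. Hence it suffices to prove the claimed bound, without its first term, for the logarithm of $\pi_D^{h-1}(\cE'')/\pi_D^{h-1}(\fS)$.

\step2{The floor inside the bubbles}
For an irreducible $\Gamma=(\gamma,\cC)$, define $\chi$ on its bubbles by giving the value $1$ to its left side and $0$ to its right side. Let $g(\Gamma)=0$ if $\|\Gamma\|>m$. Otherwise let $g(\Gamma)$ be the probability that $h-1+\chi+\phi\geq0$ on all its bubbles, where $\phi\sim\hatpi_{D'^\circ}$ independently in each bubble $D'$. We claim that $g$ is admissible.

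The pieces with $\|\Gamma\|>m$ are negligible by Lemma~\ref{lem:gap}. For the others, $1-g(\Gamma)\leq\sum_x\sum_\cK e^{-E(\cK)}$. Here $x$ is a site of a bubble, and $\cK$ is a family of contours around $x$ in that bubble, possibly empty, such that $\psi=\chi+\sum_{\kappa\in\cK}\chi_\kappa$ has $\psi_x\leq-h$.

Let $f=\min(\psi,0)$ on the bubbles and $f=0$ elsewhere. The flow $\gamma+\sum_{\kappa\in\cK}\kappa$ is the sum of $\nabla f$ and a flow between the endpoints of $\gamma$, and these two never have opposite signs on a bond. Since $n\mapsto n^p$ is superadditive,
\[
E(\gamma)+E(\cK)\geq\sfE_h+\beta|X|_1\,.
\]
Also $\int_\Gamma\vartheta\leq(\beta+1)|X|_1+o(1)$. So $W(\Gamma)e^{\int_\Gamma\vartheta-E(\cK)}$ is at most $2e^{\|\Gamma\|-\sfE_h}$. By Lemma~\ref{lem:gap} it is also at most $e^{-(\beta/5-c_0)\|\Gamma\|-\beta|\cK|}$. Take the geometric mean of these bounds with weights $0.9$ and $0.1$, and sum over $\Gamma,x,\cK$. Lemma~\ref{lem:energy} then gives the claim.

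\step3{One eighth of the contour}
Let $\Lambda'$ be a square of even side $L'=L-O(\rho+m)$, at distance at least $\rho+9m$ from $\Lambda^c$, and use the coordinates of its southeast corner. Run the chain with this $g$ from a vertex $u$ with $t(u)=0$ and $\Delta^{1/3}Y(u)\in[1,2]$. Stop it at the first point $v=S_n$ with $v_2\geq L'/2-3m$. Let $\cA'$ be the event that $0<Y(S_i)<M\Delta^{-1/3}$ for all $i\leq n$, and put
\[
\cP'=\Delta\sum_{i\leq n:\ t(S_i)>r}T(\Gamma_i)\,(Y(S_{i-1})+2m)\,.
\]
Divide the run into blocks, in each of which $t$ advances by $K\Delta^{-2/3}$. Require the rescaled $Y$ to satisfy $\cA$ in each block. By Lemma~\ref{lem:walk} and \eqref{eq:BM-lower}, a block in $\{t<r\}$ costs a factor of at least $e^{-2\eta K}$. A block in $\{t\geq r\}$ costs at least $e^{-(\lambda_1+2\eta)K}$, including its share of $e^{-\cP'}$. The one block in between costs a constant. On $\cA'$ the chain stops by level $L'/2$, and $L'/2-r=(\sfw_1/4+o(1))/\Delta$. So for some fixed $v$,
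\begin{equation}\label{eq:eighth}
\sum_{\text{runs in }\cA'\text{ ending at }v}e^{-\cP'}\prod_iW(\Gamma_i)e^{\int_{\Gamma_i}\vartheta}g(\Gamma_i)\geq\exp\big(-(\tfrac14\sfw_1\lambda_1+O(\eta))N^{1/3}\big)\,.
\end{equation}

\step4{Closing the loop}
Extend each run vertically from $v$ to the line $x_2=L'/2$, which takes $O(m)$ steps. Choose eight runs, and map them into the eight octants by the symmetries of $\Lambda'$, reversing the orientation under reflections. They join into a closed contour $\gamma$, for which the axes of $\Lambda'$ form a cut. The runs, with their clusters, lie in distinct octants and can be recovered from their union. So by \eqref{eq:animals}, $W(\gamma)$ is at least $e^{-O(m)}$ times the total weight of the $8$-tuples of runs that produce $\gamma$.

The contour stays within distance $m$ of $\Lambda'$. Since $y(0)\geq0.6N$, it also stays away from the corner squares of side $N/2$. Thus the $3m$-neighborhood of its hull lies in $D$. It follows the curve $Y=0$ up to $O(N^{1/3})$, so $|D_0|\geq(1-c_0/\beta)L_*^2$. Hence $\cE''$ holds whenever $\gamma$ is external.

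Apply \eqref{eq:W}, and apply Proposition~\ref{prop:floor} in $D$, in the outer face and in $D_0$. The terms $\zeta_x$ of outer sites farther than $3m$ from $\gamma$ cancel, and we get
\[
\frac{\pi_D^{h-1}(\gamma\text{ is external})}{\pi_D^{h-1}(\fS)}\geq W(\gamma)\,e^{\Delta|D_0|-O(N^{0.2})}\prod_{\text{pieces}}g(\Gamma)\,.
\]
All pieces have size at most $m$, so Lemma~\ref{lem:stokes} for $\Lambda'$ gives
\[
\Delta|D_0|\geq\cF(L',L')+\int_\gamma\vartheta-\sum_{\text{eight runs}}\cP'-O(m^3)\,.
\]
Sum over $\gamma$ using \eqref{eq:eighth}, note that $\cF(L',L')=\cF(L,L)-O(\rho+m)$, and let $\eta\to0$.
\end{proof}

\section{The critical window}\label{sec:window}

In this section we prove Theorems~\ref{thm:window} and~\ref{thm:point}. Let $Z^\pm(a,b)$ be the total weight of the configurations on $\Lambda_{a,b}$ that lie in $\Omega^\pm$, and put $R=Z^+/Z^-$.

A near-critical rectangle $\Lambda$ contains four squares $\Lambda_i$ of even side $0.6L_*+O(1)$, one in each corner. Theorem~\ref{thm:lower-line} applies to them, and $\bigcap_i\cU_\rho(\Lambda_i)\subset\cU_\rho(\Lambda)$. By FKG and monotonicity,
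\begin{equation}\label{eq:four-squares}
\pi_\Lambda(\cU_\rho(\Lambda))\geq\pi_{\Lambda_1}(\cU_\rho(\Lambda_1))^4\,.
\end{equation}
Proposition~\ref{prop:lower} and monotonicity in the domain now give
\begin{equation}\label{eq:rough-lower}
\log R(a,b)\geq\log\pi_{a,b}(\Omega^+)\geq-O\big((L_*-a\wedge b)^++N^{2/5}\big)\,.
\end{equation}
Proposition~\ref{prop:upper} and Lemma~\ref{lem:phases} give $\pi_{a,b}(\Omega^-)\geq e^{-o(N)}$, and then
\begin{equation}\label{eq:rough-upper}
\log R(a,b)\leq\cF(a,b)-(2\sfw_1\lambda_1-o(1))N^{1/3}\,.
\end{equation}
So both phases have probability at least $e^{-o(N)}$. By Lemma~\ref{lem:phases}, for near-critical rectangles,
\begin{equation}\label{eq:bottleneck}
\pi_{a,b}\big((\Omega^\mp)^c\big)\leq(1+e^{-cN})\,\pi_{a,b}(\Omega^\pm)\,.
\end{equation}

\subsection{Convexity in the side length}

\begin{lemma}\label{lem:convex}
For near-critical rectangles and either sign,
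\[
Z^\pm(a,b)^2\leq(1+e^{-cN})\,Z^\pm(a-1,b)\,Z^\pm(a+1,b)\,.
\]
\end{lemma}

\begin{proof}
Let $\phi,\psi\in\Omega^\pm$ be supported on $\Lambda_{a,b}$ and on $\Lambda_{a,b}+(1,0)$, respectively. As both are nonnegative, $\phi\vee\psi$ is supported on a rectangle of width $a+1$, and $\phi\wedge\psi$ on one of width $a-1$. In the minus case both have $\sfn\leq\frac25L_*^2$. In the plus case both have $\sfn\geq\frac85L_*^2-(a+1)b>\frac15L_*^2$. So neither lies in $\Omega^\mp$, and the lemma follows from \eqref{eq:AD} and \eqref{eq:bottleneck}.
\end{proof}

\subsection{The lower phase is nearly linear}

\begin{lemma}\label{lem:swap}
For near-critical rectangles and $0\leq k=o(N)$,
\[
Z^-(a-k,b)\,Z^-(a+k,b)\leq e^{O(\sqrt N)}\,Z^-(a,b)^2\,.
\]
\end{lemma}

\begin{proof}
Put $\rho=N^{2/5}$. For a near-critical $\Lambda$, we first claim that with probability $1-o(1)$ under $\pi_\Lambda(\cdot\mid\Omega^-)$,
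\begin{equation}\label{eq:typical}
\cE\text{ fails}\,,\qquad\cU_\rho(\Lambda)\text{ holds}\,,\qquad\max\phi\leq3\log N\,.
\end{equation}
The first property follows from Lemma~\ref{lem:phases}. For the second, apply \eqref{eq:AD} to the configurations on $\Lambda$ in $\Omega^-\setminus\cU_\rho(\Lambda_i)$ and the configurations on $\Lambda_i$ in $\Omega^-$. Their maxima are not in $\Omega^+$. Their minima are supported on $\Lambda_i$ and are not in $\cU_\rho(\Lambda_i)$. By \eqref{eq:bottleneck},
\[
\pi_\Lambda\big(\cU_\rho(\Lambda_i)^c\mid\Omega^-\big)\,\pi_{\Lambda_i}(\Omega^-)\leq2\,\pi_{\Lambda_i}\big(\cU_\rho(\Lambda_i)^c\big)=o(1)\,.
\]
No giant loop fits in $\Lambda_i$, so $\pi_{\Lambda_i}(\Omega^-)\to1$ by Lemma~\ref{lem:phases}. For the third property, FKG lets us drop the conditioning on $\Omega^-$. We may then raise the boundary conditions to $\lceil\log N\rceil$. Without the floor, the surface stays within $\log N$ of this level with probability $1-o(1)$ by the Peierls bound, and so the same is true with the floor.

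Now take independent $\phi$ on $[0,a+k]\times[0,b]$ and $\psi$ on $[k,a]\times[0,b]$, both conditioned on $\Omega^-$. Let $Q$ be a rectangle of width $\lceil L_*/10\rceil$, centered in both, that stops $\lceil\rho\rceil+1$ short of the top and the bottom. We claim that, with probability $1-o(1)$, $Q$ is crossed vertically by a nearest-neighbor path of sites with $\phi=\psi=h-1$.

If not, $Q$ is crossed horizontally by a $*$-path of sites at which $\phi$ or $\psi$ differs from $h-1$. On \eqref{eq:typical}, each such site is inside a loop of one of four kinds: an outermost $h$ up-loop that is not giant, or an outermost $(h-1)$ down-loop, of $\phi$ or of $\psi$. So there is a chain of distinct such loops, with consecutive interiors within distance $2$, and of total length $n\geq L_*/10$. There are at most $N^3e^{c_0n}$ such chains. One of the four kinds has total length at least $n/4$. By Lemma~\ref{lem:loops}, each chain has unconditional probability at most $e^{-\epsilon\beta n/12}$. The total is $e^{-cN}$, and the conditioning costs only $e^{o(N)}$. This proves the claim.

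Take the first vertical crossing of $Q$ on which $\phi=\psi$, in some fixed order, and extend it by two vertical rays. Exchange $\phi$ and $\psi$ strictly to the right of this path. The set $\{\phi=\psi\}$ is unchanged, so the map is injective. The two new configurations are supported on $[0,a]\times[0,b]$ and $[k,a+k]\times[0,b]$, and both have $\sfn\leq\frac25L_*^2$.

Across a bond next to a site where $\phi=\psi$, the total energy does not change. Only $O(\rho)$ bonds along the rays remain, and each costs $O(\log^pN)$. Therefore $\frac12Z^-(a-k,b)Z^-(a+k,b)$ is at most $e^{O(\sqrt N)}$ times the square of the weight of $(\Omega^+)^c$ on $\Lambda_{a,b}$. We conclude by \eqref{eq:bottleneck}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
We may assume that $\delta_h\geq N^{-1/2}$. Let $k=\lceil\sqrt{\delta_h}\,L_*\rceil$, so that $\delta_hL_*+\sqrt N=o(k)$ and $k=o(N)$. Let $a,b$ be within $2\delta_hL_*$ of $L_*$, and put
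\[
f^\pm(x)=\log Z^\pm(x,b)\,,\qquad d^\pm=f^\pm(a+1)-f^\pm(a)\,.
\]
By Lemma~\ref{lem:convex}, for either sign,
\begin{equation}\label{eq:slopes}
f^\pm(a)-f^\pm(a-k)-o(1)\leq kd^\pm\leq f^\pm(a+k)-f^\pm(a)+o(1)\,.
\end{equation}
For the minus sign, Lemma~\ref{lem:swap} shows that the two outer expressions differ by $o(k)$. So both equal $kd^-+o(k)$.

By \eqref{eq:rough-lower}, $\log R(a,b)\geq-o(k)$. By \eqref{eq:rough-upper}, $\log R(a\pm k,b)\leq\pm k\sfw_1/2+o(k)$. Substituting $f^+=f^-+\log R$ in \eqref{eq:slopes} gives
\[
kd^-+k\sfw_1/2-o(k)\leq kd^+\leq kd^-+k\sfw_1/2+o(k)\,.
\]
That is, $\log R(a+1,b)-\log R(a,b)=\sfw_1/2+o(1)$. The same holds for the second side, and so
\begin{equation}\label{eq:increment}
\log R(L+1,L+1)-\log R(L,L)=\sfw_1+o(1)\qquad\text{uniformly over }|L-L_*|\leq\delta_hL_*\,.
\end{equation}

The event defining $p_h(L)$ contains $\cE$, and by Lemma~\ref{lem:loops} it exceeds $\cE$ by probability at most $e^{-cN}$. Both phases have probability at least $e^{-o(N)}$. So Lemma~\ref{lem:phases} gives
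\[
\log\frac{p_h(L)}{1-p_h(L)}=\log R(L,L)+o(1)\,,
\]
and the increments of the left side also satisfy \eqref{eq:increment}. At $L=\lfloor L_*\rfloor$ it is $O(N^{2/5})$, by \eqref{eq:rough-lower} and \eqref{eq:rough-upper}. Its linear interpolation therefore has a zero $\sfL_h=L_*+O(N^{2/5})$. Summing the increments from $\sfL_h$ gives the first statement. The second follows because $p_h$ is increasing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:point}]
Take $L=\lfloor L_*\rfloor$, so that $\cF(L,L)=O(1)$. By Theorem~\ref{thm:window} and its proof,
\[
\log R(L,L)=-(\sfw_1+o(1))(\sfL_h-L)+o(1)\,.
\]
So \eqref{eq:rough-upper} gives $\sfL_h-L_*\geq(2\lambda_1-o(1))N^{1/3}$ for every $p\geq1$.

For the upper bound, combine Proposition~\ref{prop:lower} with \eqref{eq:four-squares} and Theorem~\ref{thm:lower-line}. If $p>1$, we may take $\rho=o(N^{1/3})$ and obtain $\log R(L,L)\geq-(2\sfw_1\lambda_1+o(1))N^{1/3}$. If $p=1$, item (2) of that theorem gives $\log R(L,L)\geq-O(N^{1/3})$.
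\end{proof}

\begin{thebibliography}{99}

\bibitem{AD78} R.~Ahlswede and D.~E. Daykin. An inequality for the weights of two families of sets, their unions and intersections. \emph{Z. Wahrsch. Verw. Gebiete} 43, 1978.

\bibitem{BK95} C.~Borgs and R.~Koteck\'y. Surface-induced finite-size effects for first-order phase transitions. \emph{J. Stat. Phys.} 79, 1995.

\bibitem{BW82} R.~Brandenberger and C.~E. Wayne. Decay of correlations in surface models. \emph{J. Stat. Phys.} 27, 1982.

\bibitem{BEF86} J.~Bricmont, A.~El~Mellouki and J.~Fr\"ohlich. Random surfaces in statistical mechanics: roughening, rounding, wetting,\,\ldots\ \emph{J. Stat. Phys.} 42, 1986.

\bibitem{CIV03} M.~Campanino, D.~Ioffe and Y.~Velenik. Ornstein--Zernike theory for finite range Ising models above $T_c$. \emph{Probab. Theory Related Fields} 125, 2003.

\bibitem{CLMST14} P.~Caputo, E.~Lubetzky, F.~Martinelli, A.~Sly and F.~L. Toninelli. Dynamics of $(2+1)$-dimensional SOS surfaces above a wall: slow mixing induced by entropic repulsion. \emph{Ann. Probab.} 42, 2014.

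\bibitem{CLMST16} P.~Caputo, E.~Lubetzky, F.~Martinelli, A.~Sly and F.~L. Toninelli. Scaling limit and cube-root fluctuations in SOS surfaces above a wall. \emph{J. Eur. Math. Soc.} 18, 2016.

\bibitem{CHKS26} J.~Chen, M.~Hegde, Y.~H. Kim and C.~Serio. The 1:2:3 scaling relation for SOS level lines. arXiv:2612.07964.

\bibitem{CL25} J.~Chen and E.~Lubetzky. The limiting law of the Discrete Gaussian level lines. arXiv:2509.04333.

\bibitem{CL26} J.~Chen and E.~Lubetzky. The limit shape and emergence of the Discrete Gaussian level lines. arXiv:2606.06612.

\bibitem{DLZ26} A.~Dembo, E.~Lubetzky and O.~Zeitouni. The law of $(1+1)$D SOS with an area tilt in a wedge. arXiv:2608.05262.

\bibitem{DH96} R.~Dobrushin and O.~Hryniv. Fluctuations of shapes of large areas under paths of random walks. \emph{Probab. Theory Related Fields} 105, 1996.

\bibitem{DKS92} R.~Dobrushin, R.~Koteck\'y and S.~Shlosman. \emph{Wulff Construction: A Global Shape from Local Interaction}. Amer. Math. Soc., 1992.

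\bibitem{FS05} P.~L. Ferrari and H.~Spohn. Constrained Brownian motion: fluctuations away from circular and parabolic barriers. \emph{Ann. Probab.} 33, 2005.

\bibitem{IST15} D.~Ioffe, S.~Shlosman and F.~L. Toninelli. Interaction versus entropic repulsion for low temperature Ising polymers. \emph{J. Stat. Phys.} 158, 2015.

\bibitem{ISV15} D.~Ioffe, S.~Shlosman and Y.~Velenik. An invariance principle to Ferrari--Spohn diffusions. \emph{Comm. Math. Phys.} 336, 2015.

\bibitem{KP86} R.~Koteck\'y and D.~Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.} 103, 1986.

\bibitem{LMS16} E.~Lubetzky, F.~Martinelli and A.~Sly. Harmonic pinnacles in the Discrete Gaussian model. \emph{Comm. Math. Phys.} 344, 2016.

\bibitem{SS96} R.~H. Schonmann and S.~B. Shlosman. Constrained variational problem with applications to the Ising model. \emph{J. Stat. Phys.} 83, 1996.

\bibitem{She05} S.~Sheffield. Random surfaces. \emph{Ast\'erisque} 304, 2005.

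\bibitem{Sim82} B.~Simon. Schr\"odinger semigroups. \emph{Bull. Amer. Math. Soc.} 7, 1982.

\end{thebibliography}

\end{document}
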